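# Goodness of Aut(F_n) and the congruence subgroup problem for its Torelli subgroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the profinite completions of $\operatorname{Aut}(F_n)$ and its Torelli subgroup $\mathrm{IA}_n$. For $n\ge 11$, we show that the kernel of the natural map between them is a central quotient of an explicit infinite group built from $K_3$ of the finite prime fields. It is the whole of this group if $\operatorname{Aut}(F_n)$ is good in the sense of Serre, and it is trivial if $\mathrm{IA}_n$ has the congruence subgroup property. We prove that for every $n\ge3$ at least one of these two properties fails. We also give an analogous obstruction to the goodness of the mapping class group.

## 1 Introduction

Let $F_n$ be a free group of rank $n$ and let $\mathrm{IA}_n$ be the kernel of the map $\operatorname{Aut}(F_n)\to \operatorname{GL}_n(\mathbb Z)$. Magnus [19] proved that $\mathrm{IA}_n$ is finitely generated, and Day–Putman [9] gave a topological proof using the complex of partial bases. For $n\ge3$, the finite quotients of $\operatorname{GL}_n(\mathbb Z)$ are described by the congruence subgroup theorem [3]. Those of $\operatorname{Aut}(F_n)$ and $\mathrm{IA}_n$ are poorly understood. This paper concerns two basic questions about them. We write $\widehat G$ for the profinite completion of a group $G$.

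**Definition.** A subgroup $G<\operatorname{Aut}(F_n)$ has the *congruence subgroup property* if the map $\widehat G\to\operatorname{Aut}(\widehat F_n)$ is injective. The kernel of this map is the *congruence kernel* of $G$.

**Definition** (Serre [22]). A group $G$ is *good* if the map $\mathrm H^k(\widehat G;M)\to \mathrm H^k(G;M)$ is an isomorphism for all $k$ and all finite $G$-modules $M$.

The questions are whether $\operatorname{Aut}(F_n)$ is good and whether $\mathrm{IA}_n$ has the congruence subgroup property. For $n=2$ both answers are positive, and Asada [2] proved that $\operatorname{Aut}(F_2)$ itself has the congruence subgroup property. Our first theorem says that in higher rank at least one answer is negative.

**Theorem A.** *Let $n\ge3$. If $\operatorname{Aut}(F_n)$ or $\operatorname{Out}(F_n)$ is good, then $\mathrm{IA}_n$ does not have the congruence subgroup property. More precisely, its congruence kernel then contains a closed subgroup which is central in $\widehat{\mathrm{IA}}_n$ and maps continuously onto every finite abelian group.*

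*Remark.* We do not determine which of the two properties fails, so our results fall short of settling either question.

In large rank we can say exactly what the two questions have in common. Let $\mathrm H_3(\operatorname{SL}_n(\widehat{\mathbb Z}))$ denote continuous homology, i.e. the Pontryagin dual of $\mathrm H^3(\operatorname{SL}_n(\widehat{\mathbb Z});\mathbb Q/\mathbb Z)$.

**Definition.** Let $\mathcal K_n$ be the quotient of $\mathrm H_3(\operatorname{SL}_n(\widehat{\mathbb Z}))$ by the closure of the image of $\mathrm H_3(\operatorname{SL}_n(\mathbb Z);\mathbb Z)$. Let $\mathcal T_n<\mathcal K_n$ be the closed subgroup generated by the prime-to-$q$ parts of the groups $\mathrm H_3(\operatorname{SL}_n(\mathbb Z_q))$, where $q$ ranges over all primes.

By Quillen [21], for $n$ large the prime-to-$q$ part of $\mathrm H_3(\operatorname{SL}_n(\mathbb Z_q))$ is $K_3(\mathbb F_q)\cong\mathbb Z/(q^2-1)$. We will see that $\mathcal T_n$ contains a copy of every finite abelian group.

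**Theorem B.** *For $n\ge11$, there is an exact sequence*
$$\mathcal K_n\xrightarrow{\ \kappa\ }\widehat{\mathrm{IA}}_n\longrightarrow\widehat{\operatorname{Aut}(F_n)}\longrightarrow\widehat{\operatorname{GL}_n(\mathbb Z)}\longrightarrow1$$
*in which $\kappa$ has central image. If $\operatorname{Aut}(F_n)$ is good, then $\kappa$ is injective. If $\mathrm{IA}_n$ has the congruence subgroup property, then $\kappa$ is trivial. If $\kappa$ is not injective, then some finite-index subgroup of $\operatorname{Aut}(F_n)$ has a central extension by a finite cyclic group which is not residually finite.*

Thus goodness would force the profinite completion of the torsion-free group $\mathrm{IA}_n$ to contain central elements of every finite order. The next theorem says that nilpotent quotients, and hence the Johnson homomorphisms, cannot detect these elements.

**Theorem C.** *For $n\ge11$, the group $\kappa(\mathcal T_n)$ has trivial image in every finite nilpotent quotient of $\mathrm{IA}_n$.*

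Goodness is also a well-known open problem for the mapping class group $\operatorname{Mod}_g$ of a closed genus $g$ surface. Let $\mathcal I_g<\operatorname{Mod}_g$ be the Torelli group.

**Theorem D.** *Let $g\ge3$, and assume that $\operatorname{Mod}_g$ is good. Then the kernel of $\widehat{\mathcal I}_g\to\widehat{\operatorname{Mod}}_g$ is central and contains a closed subgroup which maps continuously onto every finite abelian group but has trivial image in every finite nilpotent quotient of $\mathcal I_g$.*

*Remark.* Deligne [10] constructed central extensions of $\operatorname{Sp}_{2g}(\mathbb Z)$ which are not residually finite. Funar–Pitsch [12] used quantum representations to show that their pullbacks to $\operatorname{Mod}_g$ are residually finite, so they do not obstruct goodness. The same cohomology class is responsible for the central subgroup that Hain [14] found in the Malcev completion of $\mathcal I_g$; see Hain–Matsumoto [15] for the pro-$\ell$ version. This accounts for a single class, which is visible in nilpotent quotients. Theorem D says that goodness requires infinitely many more, which are not.

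*Remark.* Our proofs combine two known ideas. The first is that the failure of left exactness of profinite completion is central when the normal subgroup is finitely generated; see Anderson [1]. The second is due to Hill [16], who used the third cohomology of finite groups of Lie type to show that arithmetic groups with the congruence subgroup property have many extensions that are not residually finite. The relationship between completed homology and $K_3$ was studied by Calegari [5], and Proposition 5.1 below is in the spirit of work of Calegari–Emerton [6].

**Outline and conventions.** In §2 we express the kernel of the map of completions in terms of the cohomology of finite-index subgroups. In §3 we recall Hill's construction in the form that we need. Theorems A and D are proven in §4, and Theorems B and C in §5.

Cohomology has coefficients in $\mathbb Q/\mathbb Z$ unless otherwise specified, and the cohomology of a profinite group is continuous. If $A$ is a profinite abelian group, then $A^\vee$ is its group of continuous characters, which is a torsion group.

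## 2 Virtual cohomology

For a group $G$, define
$$\mathcal H^k(G)=\varinjlim \mathrm H^k(G'),$$
where $G'$ ranges over the finite-index normal subgroups of $G$. This is a discrete $\widehat G$-module, and as a group it is unchanged if $G$ is replaced by a finite-index subgroup. If $G$ is finitely generated, then every homomorphism $G'\to\mathbb Q/\mathbb Z$ has finite image, so $\mathcal H^1(G)=0$.

The following lemma is standard.

**Lemma 2.1.** *Let $G$ be a finitely presented group with $\mathcal H^2(G)\ne0$. Then $G$ is not good, and some finite-index subgroup of $G$ has a central extension by a finite cyclic group which is not residually finite.*

*Proof.* Let $\alpha\in \mathrm H^2(G')$ represent a nonzero element of $\mathcal H^2(G)$. Since $\mathrm H_2(G';\mathbb Z)$ is finitely generated, $\alpha$ has finite order $N$. It is thus the image of a class $\alpha'\in \mathrm H^2(G';\mathbb Z/N)$, and $\alpha'$ is nonzero on every finite-index subgroup of $G'$.

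If the extension classified by $\alpha'$ were residually finite, then it would have a finite-index subgroup meeting $\mathbb Z/N$ trivially. It would then split over a finite-index subgroup of $G'$, a contradiction.

If $G$ were good, then by Shapiro's lemma $G'$ would be good. The class $\alpha'$ would then be inflated from a finite quotient of $G'$ and would vanish on the kernel of this quotient, again a contradiction. ∎

For the rest of this section, fix a short exact sequence of finitely generated groups
$$1\longrightarrow I\longrightarrow\Gamma\longrightarrow\Lambda\longrightarrow1.\tag{1}$$
The sequence $\widehat I\to\widehat\Gamma\to\widehat\Lambda\to1$ is exact. Set
$$Z=\ker(\widehat I\to\widehat\Gamma).$$
Since $I$ is finitely generated, $\widehat I$ is the limit of the quotients of $I$ by finite-index characteristic subgroups. The conjugation action of $\Gamma$ on $I$ thus extends to a continuous action of $\widehat\Gamma$ on $\widehat I$. The conjugation action of $\widehat I$ on itself factors through this action, so $Z$ is central in $\widehat I$.

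**Proposition 2.2.** *There is a $\Gamma$-equivariant exact sequence*
$$0\longrightarrow Z^\vee\xrightarrow{\ \tau\ }\mathcal H^2(\Lambda)\longrightarrow\mathcal H^2(\Gamma).$$

*Proof.* Let $\Gamma'$ be a finite-index normal subgroup of $\Gamma$. Set $I'=I\cap\Gamma'$ and $\Lambda'=\Gamma'/I'$. We have the exact sequence
$$\mathrm H^1(\Gamma')\longrightarrow \mathrm H^1(I')^{\Gamma'}\longrightarrow \mathrm H^2(\Lambda')\longrightarrow \mathrm H^2(\Gamma').\tag{2}$$
Take the direct limit over $\Gamma'$. The first term becomes $0$, and the last two become $\mathcal H^2(\Lambda)$ and $\mathcal H^2(\Gamma)$. It remains to identify the limit of the second term.

The group $\widehat{I'}$ is the preimage of $\widehat{\Gamma'}$ in $\widehat I$, so the groups $\widehat{I'}$ form a directed family of open subgroups with intersection $Z$. Since $I'$ is finitely generated, $\mathrm H^1(I')=\mathrm H^1(\widehat{I'})$. Hence $\varinjlim \mathrm H^1(I')=Z^\vee$.

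Each $\chi\in \mathrm H^1(I')$ lies in one of the finite sets $\operatorname{Hom}(I',\mathbb Z/N)$. It is therefore fixed by a finite-index normal subgroup $\Gamma''$ of $\Gamma$ contained in $\Gamma'$, and its restriction to $I\cap\Gamma''$ is $\Gamma''$-invariant. We conclude that $\varinjlim \mathrm H^1(I')^{\Gamma'}=\varinjlim \mathrm H^1(I')=Z^\vee$, as desired. ∎

We will also need to recognize the characters of $Z$ that come from nilpotent quotients. For a prime $\ell$, let $\Gamma_{[\ell]}$ be the kernel of the action of $\Gamma$ on $\mathrm H_1(I;\mathbb Z/\ell)$. This is a finite-index subgroup containing $I$. Let $\Lambda_{[\ell]}$ be its image in $\Lambda$.

**Definition.** A character $\chi\in Z^\vee$ is *$\ell$-visible* if it factors through the image of $Z$ in a quotient of $I$ which is a finite $\ell$-group.

**Lemma 2.3.** *If $\chi$ is $\ell$-visible, then $\tau(\chi)$ is represented by a class in $\mathrm H^2(\Lambda')$, where $\Lambda'$ is a normal subgroup of $\Lambda$ which is contained in $\Lambda_{[\ell]}$ with $\ell$-power index.*

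*Proof.* Let $Q=I/K$ be a finite $\ell$-group as in the definition. Replacing $K$ by the intersection of its finitely many $\Gamma$-conjugates, we can assume that $K$ is normal in $\Gamma$. The group $\Gamma_{[\ell]}$ acts trivially on the Frattini quotient of $Q$, so it acts on $Q$ through an $\ell$-group. Let $\Gamma'<\Gamma_{[\ell]}$ be the kernel of this action.

The group $I'=I\cap\Gamma'$ is the preimage of the center of $Q$, and this center contains the image of $Z$. Extend $\chi$ to a character of the center of $Q$ and pull it back to $I'$. The result is an element of $\mathrm H^1(I')^{\Gamma'}$ representing $\chi$. The lemma now follows from (2). ∎

## 3 Central extensions of arithmetic groups

In this section, $\Lambda=\mathbf G(\mathbb Z)$, where $\mathbf G$ is either $\operatorname{SL}_n$ with $n\ge3$ or $\operatorname{Sp}_{2g}$ with $g\ge2$. We will use the following facts.

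- We have $\widehat\Lambda=\prod_q\mathbf G(\mathbb Z_q)$ (see [3]).
- The groups $\mathrm H_k(\Lambda;\mathbb Z)$ are finitely generated (see [4]). In particular, the $N$-torsion subgroup of $\mathrm H^3(\Lambda)$ is finite for all $N\geq 1$.
- The group $\mathbf G(\mathbb Z_q)$ is generated by its root subgroups, which are pro-$q$ groups. It thus has no nontrivial continuous $\ell$-group quotients for $\ell\ne q$.

The next two lemmas follow Hill's argument in [16].

**Lemma 3.1.** *There is an exact sequence*
$$\mathrm H^2(\widehat\Lambda)\longrightarrow \mathrm H^2(\Lambda)\longrightarrow\mathcal H^2(\Lambda)^\Lambda\xrightarrow{\ \partial\ }\mathrm H^3(\widehat\Lambda)\longrightarrow \mathrm H^3(\Lambda).$$
*If $\alpha\in\mathcal H^2(\Lambda)^\Lambda$ is represented by a class in $\mathrm H^2(\Lambda')$, then $\partial\alpha$ restricts to zero on $\widehat{\Lambda'}$.*

*Proof.* The direct limit of the Hochschild–Serre spectral sequences of the finite-index normal subgroups of $\Lambda$ is a spectral sequence
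$$E_2^{ij}=\mathrm H^i(\widehat\Lambda;\mathcal H^j(\Lambda))\Longrightarrow \mathrm H^{i+j}(\Lambda).$$
The row $j=1$ vanishes, which gives the exact sequence with $\partial=d_3$. The spectral sequence is natural under restriction to $\Lambda'$, so the second statement follows from the corresponding exact sequence for $\Lambda'$. ∎

**Lemma 3.2.** *If $q$ is a prime with $q\equiv1\pmod N$, then $\mathrm H^3(\mathbf G(\mathbb Z_q))$ contains an element $c_q$ of order $N$.*

*Proof.* Let $C\cong\mathbb F_q^\times$ be the diagonal subgroup of a standard $2\times2$ block $\operatorname{SL}_2(\mathbb F_q)<\mathbf G(\mathbb F_q)$. The Brauer lift of the defining representation of $\mathbf G(\mathbb F_q)$ is a virtual complex representation (see [13]). Its restriction to $C$ is the sum of $\lambda\oplus\lambda^{-1}$ and a trivial representation, where $\lambda$ is a faithful character. Its second Chern class therefore restricts to $-c_1(\lambda)^2$, which generates $\mathrm H^4(C;\mathbb Z)\cong\mathbb Z/(q-1)$.

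For finite groups we have $\mathrm H^4(-;\mathbb Z)\cong \mathrm H^3(-)$, so we can inflate this Chern class to an element of $\mathrm H^3(\mathbf G(\mathbb Z_q))$. The group $C$ lifts to $\mathbf G(\mathbb Z_q)$ via Teichmüller representatives, so the order of the inflated class is divisible by $q-1$. Take $c_q$ to be a suitable multiple of it. ∎

Each $\mathbf G(\mathbb Z_q)$ is a direct factor of $\widehat\Lambda$, so the subgroups $\mathrm H^3(\mathbf G(\mathbb Z_q))$ of $\mathrm H^3(\widehat\Lambda)$ generate their direct sum. The same holds in homology.

**Corollary 3.3.** *For $n\ge3$, the group $\mathcal T_n$ contains a copy of every finite abelian group.*

*Proof.* Fix $N$. The kernel of $\operatorname{SL}_n(\mathbb Z_q)\to\operatorname{SL}_n(\mathbb F_q)$ is a pro-$q$ group, so the prime-to-$q$ part of $\mathrm H_3(\operatorname{SL}_n(\mathbb Z_q))$ is finite. By Lemma 3.2, it contains an element of order $N$ for each of the infinitely many primes $q\equiv1\pmod N$. These elements generate an infinite direct sum of copies of $\mathbb Z/N$. The closure of the image of $\mathrm H_3(\operatorname{SL}_n(\mathbb Z);\mathbb Z)$ is a topologically finitely generated abelian group, so it meets this direct sum in a finite group. Hence $\mathcal T_n$ contains $(\mathbb Z/N)^r$ for all $r$. ∎

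## 4 The obstruction to goodness

Theorems A and D are special cases of the following.

**Theorem 4.1.** *Consider an extension (1) with $\Lambda$ as in §3, and assume that the map $\mathcal H^2(\Lambda)\to\mathcal H^2(\Gamma)$ is zero. Let $Z_0<Z$ consist of the elements that have trivial image in every finite nilpotent quotient of $I$. Then $Z_0$ maps continuously onto every finite abelian group.*

*Proof.* The group $Z_0$ is the product of its Sylow subgroups. It is thus enough to map it onto $(\mathbb Z/N)^r$, where $N$ is a power of a prime $\ell$. By Proposition 2.2 and our assumption, we can identify $Z^\vee$ with $\mathcal H^2(\Lambda)$.

Choose a finite set $S$ of primes containing $\ell$ such that the open subgroup $\widehat{\Lambda_{[\ell]}}$ contains $\mathbf G(\mathbb Z_q)$ for all $q\notin S$.

**Step 1.** *If $\chi\in(Z^\vee)^\Lambda$ is $\ell$-visible, then $\partial\chi$ restricts to zero on $\mathbf G(\mathbb Z_q)$ for all $q\notin S$.*

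Let $\Lambda'$ be the subgroup given by Lemma 2.3. For $q\notin S$, the group $\mathbf G(\mathbb Z_q)$ maps trivially to the $\ell$-group $\Lambda_{[\ell]}/\Lambda'$, so it lies in $\widehat{\Lambda'}$. Now apply Lemma 3.1.

**Step 2.** *There is a finite subgroup of $Z_0^\vee$ which surjects onto $(\mathbb Z/N)^r$.*

Let $B<\mathrm H^3(\widehat\Lambda)$ be generated by the classes $c_q$ of Lemma 3.2, where $q\notin S$ and $q\equiv1\pmod N$. This is an infinite direct sum of copies of $\mathbb Z/N$, and its image in $\mathrm H^3(\Lambda)$ is finite. The kernel of $B\to \mathrm H^3(\Lambda)$ thus contains a subgroup $B_0\cong(\mathbb Z/N)^r$. By Lemma 3.1, the group $B_0$ lies in the image of $\partial$. Since $Z^\vee$ is a torsion group, we can find a finite $\ell$-group $A<(Z^\vee)^\Lambda$ with $\partial A=B_0$.

Consider $\chi\in A$ such that $\chi|_{Z_0}=0$. Then $\chi$ factors through the image of $Z$ in the pronilpotent completion of $I$. Since $\chi$ is continuous and has $\ell$-power order, it is $\ell$-visible. By Step 1, all the coordinates of $\partial\chi\in B$ vanish, so $\partial\chi=0$. The surjection $A\to B_0$ therefore factors through the image of $A$ in $Z_0^\vee$. This completes Step 2.

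By Pontryagin duality, $Z_0$ surjects onto the dual of the subgroup constructed in Step 2. A finite abelian group is isomorphic to its dual, so the theorem follows. ∎

*Proof of Theorem A.* Let $\Gamma<\operatorname{Aut}(F_n)$ be the preimage of $\Lambda=\operatorname{SL}_n(\mathbb Z)$ and let $I=\mathrm{IA}_n$, which is finitely generated by Magnus's theorem. The map $\mathcal H^2(\Lambda)\to\mathcal H^2(\Gamma)$ is the composition
$$\mathcal H^2(\Lambda)\longrightarrow\mathcal H^2(\operatorname{Out}(F_n))\longrightarrow\mathcal H^2(\operatorname{Aut}(F_n)).$$
Both $\operatorname{Aut}(F_n)$ and $\operatorname{Out}(F_n)$ are finitely presented. If either is good, then Lemma 2.1 implies that this composition is zero, so Theorem 4.1 applies. The map $\widehat{\mathrm{IA}}_n\to\operatorname{Aut}(\widehat F_n)$ factors through $\widehat\Gamma$, so the central subgroup $Z_0$ lies in the congruence kernel of $\mathrm{IA}_n$. ∎

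*Proof of Theorem D.* Johnson [17] proved that $\mathcal I_g$ is finitely generated for $g\ge3$. The group $\operatorname{Mod}_g$ is finitely presented, so if it is good then $\mathcal H^2(\operatorname{Mod}_g)=0$. Apply Theorem 4.1 with $\Lambda=\operatorname{Sp}_{2g}(\mathbb Z)$. ∎

*Remark.* These proofs use goodness only through Lemma 2.1. The conclusions thus hold under the weaker assumption that all central extensions of finite-index subgroups by finite cyclic groups are residually finite.

## 5 The kernel in large rank

In this section, $\Lambda=\operatorname{SL}_n(\mathbb Z)$ with $n\ge11$. We compute $\mathcal H^2(\Lambda)$ in §5.1 and prove Theorems B and C in §5.2.

### 5.1 The virtual cohomology of $\operatorname{SL}_n(\mathbb Z)$

For $1\le i\le n$, let $L_i\cong\operatorname{SL}_{n-1}(\mathbb Z)$ be the subgroup of matrices whose $i$th row and column agree with those of the identity. For $m\ge3$, let $\Lambda(m)$ be the level $m$ principal congruence subgroup and set $L_i(m)=L_i\cap\Lambda(m)$. We will need the following special case of a theorem of Church–Ellenberg. What matters is that the bound on $n$ is independent of $m$.

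**Theorem** (Church–Ellenberg [7, Theorem D]). *For $n\ge11$ and $m\ge3$, the group $\mathrm H_2(\Lambda(m);\mathbb Z)$ is generated by the images of the groups $\mathrm H_2(L_i(m);\mathbb Z)$ for $1\le i\le n$.*

**Proposition 5.1.** *The group $\Lambda$ acts trivially on $\mathcal H^2(\Lambda)$.*

*Proof.* Let $r_i\colon\mathcal H^2(\Lambda)\to\mathcal H^2(L_i)$ be the restriction map. Principal congruence subgroups are cofinal among the finite-index subgroups of $\Lambda$ and of $L_i$. The theorem of Church–Ellenberg thus implies that $(r_1,\ldots,r_n)$ is injective. It is therefore enough to show that $r_i(\lambda\alpha)=r_i(\alpha)$ for all $\lambda\in\Lambda$ and $\alpha\in\mathcal H^2(\Lambda)$.

Fix $i$ and set $L=L_i$. The elements $\lambda$ for which the above holds for all $\alpha$ form a subgroup. Let $U\cong\mathbb Z^{n-1}$ be the group of matrices that differ from the identity only in the off-diagonal entries of the $i$th column. The group $\Lambda$ is generated by $U$ and its transpose, so by symmetry it suffices to deal with $\lambda=u\in U$.

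Represent $\alpha$ by a class in $\mathrm H^2(\Lambda(m))$, and let $N$ be the order of this class. Writing $U$ additively, set $P=mU\rtimes L(m)<\Lambda(m)$ and let $\pi\colon P\to L(m)$ be the projection. Define
$$\beta=\alpha|_P-\pi^*(\alpha|_{L(m)}).$$

**Claim.** *The class $\beta$ vanishes on $N^2mU\rtimes L(m)$.*

We have $N\beta=0$, and $\beta$ lies in the kernel $M$ of the restriction map $\mathrm H^2(P)\to \mathrm H^2(L(m))$. Since $\pi$ is split, $M\cong \mathrm H^2(P)/\pi^*\mathrm H^2(L(m))$. By the Hochschild–Serre spectral sequence, $M$ has a subgroup $M_1$ which is a subquotient of $\mathrm H^1(L(m);\mathrm H^1(mU))$ and for which $M/M_1$ embeds in $\mathrm H^2(mU)$.

The endomorphism $s(v,h)=(Nv,h)$ of $P$ acts on $\mathrm H^j(mU)$ as multiplication by $N^j$. It thus acts on $M_1$ by $N$ and on $M/M_1$ by $N^2$. We deduce that $s^*\beta\in M_1$, and then that $s^*s^*\beta=Ns^*\beta=0$. Since $s^2$ is an isomorphism onto $N^2mU\rtimes L(m)$, the claim follows.

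For $h\in L(N^2m)$, we have
$$u^{-1}hu=(hu-u,h)\in N^2mU\rtimes L(m).$$
By the claim, the restriction of $\alpha$ to this group is pulled back along $\pi$. Since $\pi(u^{-1}hu)=h$, the classes $u\alpha$ and $\alpha$ agree on $L(N^2m)$, as desired. ∎

**Corollary 5.2.** *The map $\partial$ is an isomorphism from $\mathcal H^2(\Lambda)$ onto $\mathcal K_n^\vee$.*

*Proof.* By definition, $\mathcal K_n^\vee$ is the kernel of $\mathrm H^3(\widehat\Lambda)\to \mathrm H^3(\Lambda)$. By Lemma 3.1 and Proposition 5.1, it is enough to show that $\mathrm H^2(\widehat\Lambda)\to \mathrm H^2(\Lambda)$ is surjective. We have $\mathrm H_2(\Lambda;\mathbb Z)\cong K_2(\mathbb Z)\cong\mathbb Z/2$ (see [20]), and this group injects into $K_2(\mathbb Z/4)$ (see [11]). It therefore injects into $\mathrm H_2(\operatorname{SL}_n(\mathbb Z/4);\mathbb Z)$. Dually, $\mathrm H^2(\Lambda)$ is inflated from $\operatorname{SL}_n(\mathbb Z/4)$. ∎

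### 5.2 The proofs of Theorems B and C

Let $\Gamma<\operatorname{Aut}(F_n)$ be the preimage of $\Lambda$ and let $I=\mathrm{IA}_n$. Since $\Gamma$ has index $2$, the group $Z$ is also the kernel of $\widehat{\mathrm{IA}}_n\to\widehat{\operatorname{Aut}(F_n)}$.

*Proof of Theorem B.* By Proposition 2.2 and Corollary 5.2, the map $\partial\tau\colon Z^\vee\to\mathcal K_n^\vee$ is injective. Define $\kappa$ to be its dual, which is a continuous surjection of $\mathcal K_n$ onto the central subgroup $Z$. This gives the exact sequence.

If $\kappa$ is not injective, then $\tau$ is not surjective, so Proposition 2.2 implies that $\mathcal H^2(\Gamma)\ne0$. By Lemma 2.1, the group $\operatorname{Aut}(F_n)$ is then not good and has a finite-index subgroup with a central extension of the stated form. Finally, $Z$ lies in the congruence kernel of $\mathrm{IA}_n$, so it is trivial if $\mathrm{IA}_n$ has the congruence subgroup property. ∎

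*Proof of Theorem C.* A finite nilpotent group is the product of its Sylow subgroups. It is thus enough to show that for each prime $\ell$, every $\ell$-visible character $\chi\in Z^\vee$ vanishes on $\kappa(\mathcal T_n)$. Equivalently, we must show that $\partial\tau(\chi)$ pairs trivially with the prime-to-$q$ part of $\mathrm H_3(\operatorname{SL}_n(\mathbb Z_q))$ for all $q$.

For $q=\ell$, this holds because $\chi$ has $\ell$-power order. Assume, therefore, that $q\ne\ell$. Cohen–Pakianathan [8], Farb, and Kawazumi [18] proved that there is an equivariant isomorphism
$$\mathrm H_1(\mathrm{IA}_n;\mathbb Z)\cong\operatorname{Hom}(\mathbb Z^n,\textstyle\bigwedge^2\mathbb Z^n).$$
It follows that $\Lambda_{[\ell]}$ contains the level $\ell$ principal congruence subgroup, so its closure contains $\operatorname{SL}_n(\mathbb Z_q)$. Let $\Lambda'$ be the subgroup given by Lemma 2.3. Since $\operatorname{SL}_n(\mathbb Z_q)$ has no nontrivial $\ell$-group quotients, it lies in $\widehat{\Lambda'}$. Lemma 3.1 now shows that $\partial\tau(\chi)$ restricts to zero on $\operatorname{SL}_n(\mathbb Z_q)$, and we are done. ∎
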